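\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mult}{\mathrm{mult}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\proof}{\noindent{\em Proof: }}
\newcommand{\qed}{\hspace{\fill}$\square$}
\newcommand{\ra}{\rightarrow}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newenvironment{remark}{\noindent\refstepcounter{theorem}{\bf
Remark \thetheorem} }{}

\title{Seshadri constants of moduli spaces of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

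\begin{document}

\maketitle

\begin{abstract}
\noindent
Let $\kappa$ be the standard ample class on the moduli
space $\Mbar_{g,n}$ of stable pointed curves, where
$2g+n\ge9$.  We prove that the Seshadri constant of
$\kappa$ at a very general point is at least
$(2g-2+n)/12$.  For $n\ge1$ this is sharp up to a factor
of 12.  It follows that for $g\ge29$ every curve through a
very general point of $\Mbar_g$ has geometric genus
greater than $g/72$.  It also follows that there is one
integer $m$ such that the $m$th pluricanonical map of
$\Mbar_g$ is birational for all $g\ge22$, and that
Teichm\"uller modular forms of weight 446 define a
birational map on $M_g$ for all $g\ge5$.
\end{abstract}

\section{Introduction}

     Let $\Mbar_g$ be the moduli space of stable complex
curves of genus $g$.  By the work of Harris-Mumford
\cite{HM}, Eisenbud-Harris \cite{EH}, and
Farkas-Jensen-Payne \cite{FJP}, this variety is of general
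type for $g\ge22$.  In particular, a curve which passes
through a very general point of $\Mbar_g$ has geometric
genus at least 2.  The problem of measuring how far
$\Mbar_g$ is from being rational when $g$ is large is
among those raised by Bastianelli, De Poi, Ein,
Lazarsfeld, and Ullery \cite{BDELU}.  One measure is the
{\em covering genus}, which is the least geometric genus
of a curve through a very general point.  We show that
the covering genus of $\Mbar_g$ tends to infinity with
$g$, and that it does so at least linearly.

     The covering genus is controlled by the Seshadri
constants introduced by Demailly \cite{dem}, and so is the
behavior of the pluricanonical maps.  The general theorems
on these subjects become weaker as the dimension grows.
Ein, K\"uchle, and Lazarsfeld \cite{EKL} bound the
Seshadri constant of an ample line bundle at a very
general point of a $d$-fold from below by $1/d$.
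Hacon-McKernan \cite{HMc} and Takayama \cite{tak} show
that the $m$th pluricanonical map of a $d$-fold of general
type is birational once $m$ exceeds a constant which
depends on $d$.  For the class $\kappa$ on $\Mbar_g$ we
obtain the lower bound $d/18$, where $d=3g-3$.  Since this
is proportional to the dimension, it gives birationality
statements in which $g$ does not appear.  We know of no
earlier linear lower bound for the Seshadri constant or
the covering genus.  We determine the order of magnitude
of the Seshadri constant of $\Mbar_{g,n}$ only for
$n\ge1$, and we prove nothing about the covering gonality
or the degree of irrationality of $\Mbar_g$.

     A Seshadri constant can only drop under
specialization, so it is enough to find one point at which
it is large.  The point we use is a rational nodal curve
obtained by gluing vertices of a regular polygon in pairs.
In Section~\ref{fam} we prove two inequalities for
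one-parameter families.  The first will apply to families
which smooth some nodes of this curve, and the second to
families which smooth none.  In Section~\ref{sesh} we
combine them to bound the Seshadri constant.  In
Section~\ref{apps} we draw the consequences for
subvarieties and linear systems.
\medskip

\noindent{\bf Notation} \\[\medskipamount]
$\Mbar_{g,n}=$ coarse moduli space of stable $n$-pointed
curves of genus $g$ over $\C$ \\
$M_{g,n}=$ open subset of smooth curves; we omit $n$ when
$n=0$ \\
$\lambda=$ Hodge class \\
$\delta=$ total boundary class of the moduli stack; on
$\Mbar_g$, $\delta=\delta_0+\dots+\delta_{\lfloor g/2\rfloor}$ \\
$\kappa=$ the class $\kappa_1$ of Arbarello and Cornalba;
on $\Mbar_g$, $\kappa=12\lambda-\delta$ \\
$B=$ smooth connected projective curve \\
$\omega_{S/B}=$ relative dualizing sheaf of a family
$S\ra B$ \\
$\eps(A;x)=$ Seshadri constant of $A$ at $x$ \\[.1cm]
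Classes on the moduli stack are viewed as $\Q$-Cartier
classes on $\Mbar_{g,n}$.  A property holds at a very
general point if it holds outside a countable union of
proper subvarieties.

\section{Families of pointed curves} \label{fam}

     Our reference for standard facts about stable curves
is \cite{ACG}.  Let $f:S\ra B$ be a family of stable
$r$-pointed curves of genus $h$, with sections
$\sigma_1,\dots,\sigma_r$, and set
\begin{equation} \nonumber
L=\omega_{S/B}(\sigma_1+\dots+\sigma_r),\qquad e=2h-2+r.
\end{equation}
Then $L$ is ample of degree $e$ on each fiber, and
$L\cdot\sigma_i=0$ for every $i$.  The degree of the
pullback of $\kappa$ to $B$ is $\kappa(f)=L^2$.

     Throughout this section we assume that the general
fiber of $f$ is smooth.  At a node of the fiber over
$b\in B$ the surface $S$ then has a local equation
$uv=\tau$, with $\tau$ a nonzero element of
$\widehat{\OO}_{B,b}$.  The order of $\tau$ is the
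{\em thickness} of the node.

     Our first inequality combines the slope inequality of
Cornalba-Harris \cite{CH} and Xiao \cite{xiao} with a
classical use of the Hodge index theorem (compare
\cite{szp}).  The slope inequality says that if $h\ge2$
and $r=0$ then $(8h+4)\deg\lambda\ge h\deg\delta$.  Here
$\deg\delta$ is the sum of the thicknesses of all the
nodes.

\begin{prop} \label{nodes}
Let $h\ge1$, and let $\nu$ be the sum of the thicknesses
of the nodes which lie in irreducible fibers of $f$.  Then
\begin{equation} \nonumber
\kappa(f)\ge\frac{e\nu}{8h+4}.
\end{equation}
\end{prop}

\proof Let $S'\ra B$ be the stable family obtained by
forgetting all the sections if $h\ge2$, and all but one if
$h=1$.  Write $\lambda'$ and $\delta'$ for the degrees of
its Hodge and boundary classes.  The contraction
$c:S\ra S'$ is an isomorphism near each irreducible fiber
of $f$, so $\delta'\ge\nu$.  Set $W=c^*\omega_{S'/B}$.
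The singularities of $S'$ are rational double points, so
$\omega_{S/B}-W$ is an effective divisor contained in
fibers.  Since $L$ is ample on fibers and
$L\cdot\sigma_i=0$ we get
\begin{equation} \label{LW}
L^2=L\cdot\omega_{S/B}\ge L\cdot W.
\end{equation}

     If $h=1$ then $W$ is the pullback of a line bundle of
degree $\lambda'=\delta'/12$ on $B$.  Hence
$L\cdot W=e\delta'/12$, and the claim follows from
(\ref{LW}).

     Suppose $h\ge2$.  The slope inequality gives
\begin{equation} \label{WW}
W^2=12\lambda'-\delta'\ge\frac{h-1}{2h+1}\,\delta'.
\end{equation}
Set $\rho=e/(2h-2)\ge1$.  Then $L-\rho W$ has degree 0 on
the fibers, so $(L-\rho W)^2\le0$ by the Hodge index
theorem on a resolution of $S$.  Together with (\ref{LW})
this yields
\begin{equation} \nonumber
L^2+\rho^2W^2\le2\rho\,L\cdot W\le2\rho\,L^2.
\end{equation}
Therefore by (\ref{WW}) we have
\begin{equation} \nonumber
L^2\ge\frac{\rho^2}{2\rho-1}\,W^2\ge\frac{\rho}{2}\,W^2
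\ge\frac{e\delta'}{8h+4}\ge\frac{e\nu}{8h+4},
\end{equation}
as required. \qed \medskip

     For $h=0$ we count certain smooth fibers instead of
nodes.  Call a set of $r$ points of $\PP^1$ a {\em regular
polygon} if some automorphism of $\PP^1$ carries it to the
set of $r$th roots of unity.  We need an equation for
regular polygons which is symmetric in the points and
whose degree is independent of $r$.  Let $r\ge4$ and
$y=(y_1,\dots,y_r)$.  Define $p_j=p_j(y)$ and $H(y)$ by
\begin{equation} \nonumber
\prod_{i=1}^r(1+y_it)=\sum_{j=0}^r\binom{r}{j}p_jt^j,
\qquad
H(y)=\det\begin{pmatrix}p_0&p_1&p_2\\p_1&p_2&p_3\\
p_2&p_3&p_4\end{pmatrix}.
\end{equation}
Thus $H$ is a symmetric homogeneous polynomial of
degree~6.  The second part of the next lemma is a case of
Gundelfinger's theorem on binary forms (see \cite{kung}).
We include the short proof.

\begin{lemma} \label{hankel}
(a) For every $c$ we have $H(y_1+c,\dots,y_r+c)=H(y)$.
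\\[\smallskipamount]
(b) Let $z_1,\dots,z_r\in\C$ be distinct and set
$y_i=1/(z-z_i)$.  Then $H(y)=0$ in $\C(z)$ if and only if
$\{z_1,\dots,z_r\}$ is a regular polygon.
\end{lemma}

\proof (a) Let $\Lambda$ be the linear form on polynomials
in $T$ of degree $\le4$ such that $\Lambda(T^j)=p_j(y)$.
Since $p_j$ is the average of the products of $j$ distinct
variables, we have
$p_j(y_1+c,\dots,y_r+c)=\Lambda((T+c)^j)$.  Hence the two
sides of the identity are the Gram determinants of the
pairing $(u,v)\mapsto\Lambda(uv)$ in the bases
$1,T+c,(T+c)^2$ and $1,T,T^2$.  The change of basis has
determinant 1.

     (b) Set $P(z)=\prod_i(z-z_i)$ and $F(X,Y)=Y^rP(X/Y)$.
Then $\prod_i(1+y_it)=P(z+t)/P(z)$, so
\begin{equation} \label{pj}
p_j=\frac{(r-j)!}{r!}\cdot\frac{P^{(j)}}{P}.
\end{equation}
Let $Q_0$, $Q_1$, $Q_2$ be the values of $F_{YY}$,
$F_{XY}$, $F_{XX}$ at $(z,1)$.  For $0\le i\le2$, Euler's
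identity applied to $\partial_X^iF$ and its derivatives
gives
\begin{align*}
Q_0^{(i)}+2zQ_1^{(i)}+z^2Q_2^{(i)}&=(r-i)(r-i-1)P^{(i)} \\
Q_1^{(i)}+zQ_2^{(i)}&=(r-i-1)P^{(i+1)} \\
Q_2^{(i)}&=P^{(i+2)}.
\end{align*}
By (\ref{pj}) the right sides are obtained from $p_i$,
$p_{i+1}$, $p_{i+2}$ by multiplying by $r!P/(r-i-2)!$.
Hence the Wronskian of $Q_0,Q_1,Q_2$ is a nonzero constant
times $P^3H(y)$.  It follows that $H(y)=0$ if and only if
$F$ is killed by a nonzero quadratic form in
$\partial_X,\partial_Y$ with constant coefficients.  After
a linear change of variables this form is $\partial_X^2$
or $\partial_X\partial_Y$.  In the first case $Y^{r-1}$
would divide $F$, which is impossible since $F$ has
distinct roots.  The second case occurs exactly when
$F=aX^r+bY^r$, and then $ab\not=0$ for the same reason.
\qed \medskip

     Let $Z\subset M_{0,r}$ be the finite set of pointed
curves whose marked points, taken in any order, form a
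regular polygon.  We give $Z$ the reduced scheme
structure.

\begin{prop} \label{polygons}
Let $h=0$ and $r\ge4$, and suppose the map
$\beta:B\ra\Mbar_{0,r}$ defined by $f$ is not constant.
Let $m$ be the length of the scheme $\beta^{-1}(Z)$.  Then
$\kappa(f)\ge em/6$.
\end{prop}

\proof We work first on the universal curve over
$\Mbar_{0,r}$.  Taking residues at the marked points
identifies the direct image of $L$ with the trivial bundle
of vectors in $\C^r$ with sum 0, and the corresponding
global sections generate $L$ (see \cite{kap}).  For $i<r$
let $\eta_i$ be the section with residue $1$ along
$\sigma_i$, residue $-1$ along $\sigma_r$, and residue 0
along the other sections.  Set $\eta_r=0$.  Then
$\theta=H(\eta_1,\dots,\eta_r)$ is a global section of
$L^{\otimes6}$.

     On a smooth fiber choose a coordinate $z$ which takes
finite values $z_i$ at the marked points, and set
$y_i=1/(z-z_i)$.  Then $\eta_i=(y_i-y_r)\,dz$, so
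$\theta=H(y)\,dz^6$ by Lemma~\ref{hankel}(a).  By
Lemma~\ref{hankel}(b), $\theta$ vanishes identically on a
smooth fiber if and only if that fiber lies over $Z$.

     Now pull $\theta$ back to the integral surface $S$.
Since $\beta$ is not constant and its image meets
$M_{0,r}$, the result is nonzero.  It vanishes on the
inverse image of the scheme $\beta^{-1}(Z)$.  Hence
$6L-f^*\beta^{-1}(Z)$ is linearly equivalent to an
effective divisor.  Intersecting with the globally
generated bundle $L$ gives $6L^2-em\ge0$. \qed

\section{Seshadri constants} \label{sesh}

     Let $A$ be a nef $\Q$-Cartier class on a projective
variety of dimension $d$ and let $x$ be a smooth point.
The Seshadri constant of $A$ at $x$ is
\begin{equation} \nonumber
\eps(A;x)=\inf_C\frac{A\cdot C}{\mult_xC},
\end{equation}
where $C$ runs through the integral curves containing $x$.
We need two standard facts from \cite[\S5.1]{laz}.  The
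first is that every subvariety $V$ of dimension $k\ge1$
through $x$ satisfies
\begin{equation} \label{subvar}
A^k\cdot V\ge\eps(A;x)^k.
\end{equation}
The second concerns the blowup $\mu$ of $x$, with
exceptional divisor $E$.  For $s\ge0$ the class
$\mu^*A-sE$ is nef if and only if $s\le\eps(A;x)$.  If $A$
is ample then this class is ample if and only if
$0<s<\eps(A;x)$.

     Since ampleness is an open condition in families, for
$A$ ample and $s>0$ rational the smooth points with
$\eps(A;x)>s$ form a Zariski open set.  Hence $\eps(A;x)$
attains its maximum over the smooth points at a very
general point (compare \cite[\S1]{EKL}).  The class
$\kappa$ is ample on $\Mbar_{g,n}$ by \cite{cor}.  We
write $\eps_{g,n}$ for its Seshadri constant at a very
general point.

\begin{theorem} \label{main}
Suppose $2g+n\ge9$.  Then
\\[\smallskipamount]
(a) $\eps_{g,n}\ge(2g-2+n)/12$.
\\[\smallskipamount]
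(b) If $n\ge1$ then $\eps_{g,n}\le2g-3+n$.
\end{theorem}

     We start by constructing the point at which (a) will
be checked.  Set $r=2g+n$ and $e=r-2$.

\begin{lemma} \label{point}
It is possible to mark $n$ of the $r$th roots of unity in
$\PP^1$, and to glue the others in pairs, so that the
resulting stable $n$-pointed curve $X_0$ of genus $g$ has
no nontrivial automorphism.
\end{lemma}

\proof Label the roots of unity by $\Z/r\Z$ in cyclic
order.  An automorphism of $X_0$ lifts to an automorphism
$\gamma$ of $\PP^1$ which permutes them.  Then $\gamma$
preserves the unit circle, so it acts on the labels by
$i\mapsto a\pm i$ for some $a$.  If this action is trivial
then so is $\gamma$.

     If $n\ge2$ we include $0$ and $1$ among the marked
points, which forces the action to be trivial.  If $n=1$
we mark $0$ and include $\{1,2\}$ and $\{-1,-3\}$ among
the pairs.  The only nontrivial possibility is then
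$i\mapsto-i$, which does not preserve the pairing.  If
$n=0$ then $r\ge10$, and we use the pairs
\begin{equation} \nonumber
\{0,2\},\;\{1,5\},\;\{3,4\},\;\{6,7\},\;\{8,9\},\dots,
\{r-2,r-1\}.
\end{equation}
The only pair whose elements differ by $\pm2$ is
$\{0,2\}$, so the only nontrivial possibility is
$i\mapsto2-i$.  This sends $\{1,5\}$ to $\{1,-3\}$, which
is not one of the pairs since $r>8$. \qed \medskip

     Let $x_0\in\Mbar_{g,n}$ be the point corresponding to
$X_0$.  By Lemma~\ref{point} the moduli stack and the
coarse space agree near $x_0$.  In particular $x_0$ is a
smooth point.  Therefore (a) is a consequence of the
following:

\begin{prop} \label{special}
$\eps(\kappa;x_0)\ge e/12$.
\end{prop}

\proof Let $C$ be an integral curve through $x_0$.  There
is a family $X\ra B$ of stable $n$-pointed curves whose
moduli map $\phi:B\ra\Mbar_{g,n}$ has image $C$.  Since
the fiber $X_0$ is integral, so is the geometric generic
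fiber.  Let $h$ be its geometric genus; then it has $g-h$
nodes.

     After replacing $B$ by a finite cover we may assume
that the branches at these nodes are defined over $\C(B)$.
We may also assume that the normalization of the generic
fiber, with these branches as additional marked points,
extends to a family $f:S\ra B$ of stable curves of genus
$h$ with $n+2(g-h)$ sections.  The general fiber of $f$ is
smooth, and the bundle $L$ of Section~\ref{fam} has degree
$2h-2+n+2(g-h)=e$ on the fibers.  Gluing the additional
sections in pairs gives a stable family with the same
generic fiber as $X$, which is therefore isomorphic to
$X$.  The gluing map pulls $\kappa$ back to $\kappa$.

     Let $N$ be the degree of $B$ over $C$, and let
$D=\sum_bm_b\,b$ be the scheme $\phi^{-1}(x_0)$, viewed as
a divisor on $B$.  Then
\begin{equation} \label{degs}
\kappa(f)=N\,(\kappa\cdot C),\qquad\deg D=N\,\mult_{x_0}C.
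\end{equation}

     Suppose $h\ge1$, and let $b$ be in the support of
$D$.  The fiber $S_b$ is a partial normalization of $X_0$,
so it is irreducible and has $h$ nodes.  Near each of
these nodes $S\ra X$ is an isomorphism.  Hence the local
equation there is $uv=\tau$, where $\tau$ is the pullback
of a function on the deformation space of $X_0$ which
vanishes at $x_0$.  It follows that each of the $h$ nodes
has thickness at least $m_b$.  By
Proposition~\ref{nodes} we get
\begin{equation} \nonumber
\kappa(f)\ge\frac{eh}{8h+4}\deg D\ge\frac{e}{12}\deg D.
\end{equation}

     Suppose $h=0$.  Then $\phi=\xi\circ\beta$, where
$\beta:B\ra\Mbar_{0,r}$ is not constant and $\xi$ is the
gluing map.  As a map to the moduli stack $\xi$ is finite
and unramified \cite[\S3]{knu}, so the scheme
$\xi^{-1}(x_0)$ is reduced.  It is contained in $Z$ by the
construction of $X_0$.  Hence $D$ is a subscheme of
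$\beta^{-1}(Z)$, and Proposition~\ref{polygons} gives
$\kappa(f)\ge(e/6)\deg D$.

     In both cases (\ref{degs}) shows that
$\kappa\cdot C\ge(e/12)\,\mult_{x_0}C$. \qed \medskip

     To prove (b), let $C$ be a general fiber of the map
$q:\Mbar_{g,n}\ra\Mbar_{g,n-1}$ which forgets the last
point.  We have $\kappa=q^*\kappa+\psi_n$, where the
cotangent class $\psi_n$ has degree $2g-2+(n-1)$ on $C$.
Hence $\eps_{g,n}\le\kappa\cdot C=2g-3+n$.  This finishes
the proof of Theorem~\ref{main}. \medskip

\begin{remark}
For $n=0$ the order of growth remains undetermined.  The
asymptotics for Weil-Petersson volumes in \cite{MZ} give
$\kappa^{3g-3}\le c^g(3g-3)!\,(2g)!$ for some constant
$c$.  Hence by (\ref{subvar}) we have
$\eps_{g,0}=O(g^{5/3})$, while Theorem~\ref{main} gives
$\eps_{g,0}\ge(g-1)/6$.  No irreducible nodal curve can be
used to get more than a linear bound, since moving one
branch of a node traces out a curve of $\kappa$-degree at
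most $2g-3$.
\end{remark} \medskip

     Applying the theorem to the image of a family gives
the following:

\begin{cor}
Let $g\ge5$, and let $X\ra B$ be a nonisotrivial family of
stable curves which has a very general curve of genus $g$
as a fiber.  Then $\omega_{X/B}^2\ge(g-1)/6$, whatever the
genus of $B$.
\end{cor}

\section{Subvarieties and linear systems} \label{apps}

     In this section $n=0$, $g\ge5$, and $d=3g-3$.  Thus
Theorem~\ref{main} says that $\eps_{g,0}\ge d/18$.  Let
$\pi:Y\ra\Mbar_g$ be a projective resolution which is an
isomorphism over the smooth locus.  We say that a class is
{\em $\Q$-effective} if it is $\Q$-linearly equivalent to
an effective $\Q$-divisor.

     To pass from $\kappa$ to the canonical class we use
three known results.  Harris and Mumford \cite{HM} showed
that
\begin{equation} \nonumber
K_{\Mbar_g}=13\lambda-2\delta-\delta_1,
\end{equation}
and that pluricanonical forms on the smooth locus of
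$\Mbar_g$ extend to $Y$.  The Brill-Noether divisors (for
$g$ odd) and the Petri divisors (for $g$ even) of
Eisenbud and Harris \cite{EH} provide a $\Q$-effective
class
\begin{equation} \label{BN}
G=s\lambda-\delta_0-\sum_{i\ge1}b_i\delta_i,
\qquad s\le6+\frac{14}{g},\quad b_i\ge2.
\end{equation}

\begin{lemma} \label{canonical}
Let $g\ge29$ and set $a=(g-28)/(6g)$.  Then
$K_Y-a\pi^*\kappa$ is $\Q$-effective.
\end{lemma}

\proof Write $K_{\Mbar_g}-a\kappa-(2-a)G$ in terms of
$\lambda$ and the $\delta_i$.  By (\ref{BN}) the
coefficient of $\lambda$ is at least
\begin{equation} \nonumber
13-12a-(2-a)\left(6+\frac{14}{g}\right)=\frac{14a}{g}>0.
\end{equation}
The coefficient of $\delta_0$ is 0, that of $\delta_1$ is
$(2-a)b_1-3+a\ge1-a$, and that of $\delta_i$ for $i\ge2$
is $(2-a)(b_i-1)$.  Since $12\lambda=\kappa+\delta$ is
$\Q$-effective, so is $K_{\Mbar_g}-a\kappa$.

     Choose $l\ge1$ such that $lK_{\Mbar_g}$ is Cartier,
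$la\kappa$ is very ample, and $lK_{\Mbar_g}-la\kappa$ has
a nonzero section $s_0$.  For each section $s_1$ of
$la\kappa$ the pluricanonical form $s_0s_1$ is regular on
$Y$.  The sections $s_1$ generate $\pi^*(la\kappa)$, so
$s_0$ is a regular section of $lK_Y-\pi^*(la\kappa)$. \qed

\begin{cor} \label{genus}
Let $g\ge29$, let $V\subset\Mbar_g$ be a subvariety of
dimension $k\ge1$ through a very general point, and let
$\tilde{V}$ be a resolution of $V$.  Then
\begin{equation} \nonumber
\vol(K_{\tilde{V}})>\left(\frac{g-29}{36}\right)^k.
\end{equation}
In particular, the covering genus of $\Mbar_g$ is greater
than $(g+43)/72$.
\end{cor}

\proof We replace $V$ by its strict transform in $Y$ and
use the usual argument with covering families.  The
subvarieties of $Y$ fall into countably many families,
each with a simultaneous resolution $\V\ra T$ which is
smooth and projective over a smooth variety $T$.  By
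generic smoothness, a very general point $y\in Y$ is not a
critical value of any of the maps $u:\V\ra Y$.  So if
$y\in V$, and $\tilde{V}$ is the fiber over $t\in T$, then
$T_{\V}|_{\tilde{V}}\ra u^*T_Y|_{\tilde{V}}$ is
generically surjective.  A general subspace of dimension
$d-k$ in the tangent space of $T$ at $t$ determines a
subbundle of $T_{\V}|_{\tilde{V}}$ of rank $d$ on which
this map is generically an isomorphism.  This subbundle is
an extension of a trivial bundle by $T_{\tilde{V}}$.
Taking determinants we see that
$K_{\tilde{V}}-u^*K_Y|_{\tilde{V}}$ is effective.

     We may assume that $y$ avoids a fixed effective
$\Q$-divisor representing $K_Y-a\pi^*\kappa$.  Then by
(\ref{subvar}) and Theorem~\ref{main} we get
\begin{equation} \nonumber
\vol(K_{\tilde{V}})\ge(a\pi^*\kappa)^k\cdot V
\ge\left(\frac{(g-28)(g-1)}{36g}\right)^k
>\left(\frac{g-29}{36}\right)^k.
\end{equation}
If $\tilde{V}$ is a curve of genus $b$ this reads
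$2b-2>(g-29)/36$. \qed \medskip

     The next lemma is Demailly's argument \cite{dem} for
separating points with adjoint bundles.  The dimension
cancels out of the hypothesis because our bound for
$\eps_{g,0}$ is proportional to $d$.

\begin{lemma} \label{adjoint}
Let $M$ be an integral divisor on $Y$ such that
$M-c\pi^*\kappa$ is $\Q$-effective for some rational
number $c>36$.  Then $|K_Y+M|$ defines a map which is
birational onto its image.
\end{lemma}

\proof Set $A=c\pi^*\kappa$ and write
$M\sim_{\Q}A+\Delta$ with $\Delta$ effective.  Choose a
rational number $d'$ with $d<d'<cd/36$.  By
Theorem~\ref{main} there is a nonempty open set
$U\subset Y$, disjoint from $\Delta$ and lying over the
smooth locus of $\Mbar_g$, on which $\eps(A;y)>2d'$.  Let
$\mu:Y'\ra Y$ be the blowup of two distinct points
$y_1,y_2\in U$, with exceptional divisors $E_1$, $E_2$.
The classes $\mu^*A-2d'E_i$ are nef, and hence so is their
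average $\mu^*A-d'(E_1+E_2)$.  Since $A$ is nef and big
and $d<d'$, the class $\mu^*A-d(E_1+E_2)$ is nef and big.
We have
\begin{equation} \nonumber
K_{Y'}+\mu^*M-d(E_1+E_2)=\mu^*(K_Y+M)-E_1-E_2.
\end{equation}
Let $\J$ be the multiplier ideal of $\mu^*\Delta$.  The
Nadel vanishing theorem \cite[Th.\,9.4.8]{laz} gives
\begin{equation} \nonumber
H^1\bigl(Y',\OO_{Y'}(\mu^*(K_Y+M)-E_1-E_2)\otimes\J\bigr)=0.
\end{equation}
Since $\J$ is trivial near $E_1\cup E_2$, every section of
$\mu^*(K_Y+M)$ on $E_1\cup E_2$ extends to $Y'$.  Hence
$|K_Y+M|$ separates any two points of $U$. \qed \medskip

     A {\em Teichm\"uller modular form} of weight $w$ is a
section of $\lambda^{\otimes w}$ on the stack of smooth
curves of genus $g$.

\begin{cor} \label{forms}
Let $g\ge5$ and $w\ge446$.  Then the quotients of
Teichm\"uller modular forms of weight $w$ generate the
function field of $M_g$.
\end{cor}

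\proof Let $M_g^0\subset M_g$ be the set of curves without
nontrivial automorphisms, which we view as an open subset
of $Y$.  A rational section of the Hodge line bundle on
the stack of stable curves determines a $\Q$-divisor $R$
of class $\lambda$ on $\Mbar_g$ which is integral on
$M_g^0$.  Set $M=\lceil(w-13)\pi^*R\rceil$.  Since
$12\lambda=\kappa+\delta$, Lemma~\ref{adjoint} applies
with $c=(w-13)/12>36$.  The canonical bundle of $M_g^0$ is
$\lambda^{\otimes13}$, so sections of $K_Y+M$ restrict to
sections of $\lambda^{\otimes w}$ on $M_g^0$.  These
extend to the stack of smooth curves, in which the
complement of $M_g^0$ has codimension at least 2. \qed
\medskip

\begin{remark}
Restrictions of Siegel modular forms for
$\mathrm{Sp}_{2g}(\Z)$ do not suffice for
Corollary~\ref{forms}.  When $g>2w$ every such form of
weight $w$ is a linear combination of theta series of even
unimodular lattices of rank $2w$ (see \cite{fre}).  These
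span a space whose dimension is bounded independently of
$g$.
\end{remark} \medskip

     Finally, by Lemma~\ref{canonical} we may apply
Lemma~\ref{adjoint} to $M=(m-1)K_Y$ as soon as
$(m-1)a>36$.  This gives the first statement below.  The
second follows from it, because each of the seven
varieties $\Mbar_g$ with $22\le g\le28$ is of general type
\cite{HM,EH,FJP}.

\begin{cor}
If $g\ge29$ and
\begin{equation} \nonumber
m>1+\frac{216g}{g-28}
\end{equation}
then the $m$th pluricanonical map of $\Mbar_g$ is
birational onto its image.  Hence there is an integer
$m_0$ such that this map is birational onto its image for
all $m\ge m_0$ and all $g\ge22$.
\end{cor}

\end{document}
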